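\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,booktabs,parskip,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{ques}{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Uniform spectral gap in all degrees]{Arithmetic hyperbolic 3-manifolds with uniform spectral gap in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite tower of closed arithmetic hyperbolic rational homology 3-spheres with a uniform spectral gap on both functions and coexact 1-forms. This answers a question of Sarnak. More generally, every finitely presented group with property (T) is a quotient of the fundamental group of a closed arithmetic hyperbolic 3-manifold whose associated finite covers have such a gap. We then show that in any sequence of distinct closed hyperbolic rational homology 3-spheres with both gaps, the order of the first homology grows exponentially in the volume.
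\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a closed orientable hyperbolic 3-manifold $M$, let $\lambda(M)$ be the smallest eigenvalue of the Hodge Laplacian on 1-forms, zero included. It is positive exactly when $M$ is a rational homology sphere. In that case it is the smaller of the spectral gaps on mean-zero functions and on coexact 1-forms, and it bounds from below every nonzero eigenvalue in every degree. A sequence of distinct manifolds with $\inf\lambda(M_i)>0$ is thus a hyperbolic analogue of a high dimensional spectral expander.

Abdurrahman--Adve--Giri--Lowe--Zung \cite{AAGLZ} constructed infinitely many hyperbolic homology spheres with a uniform gap on coexact 1-forms. These are long chains of blocks, so their gap on functions tends to zero. The same authors found manifolds with both gaps in the nonzero spectrum, but with large first Betti number. They recorded Sarnak's question of whether hyperbolic rational homology spheres can have both gaps \cite[Question 1]{AAGLZ}, and asked whether the coexact gap alone can be achieved by arithmetic ones \cite[Question 2]{AAGLZ}. Our first theorem gives both with a single tower.

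\begin{thm}\label{thm:tower}
There is an infinite tower $\cdots\to M_2\to M_1\to M_0$ of distinct finite regular covers of a closed arithmetic hyperbolic 3-manifold $M_0$ with $\inf_i\lambda(M_i)>0$. In particular, the $M_i$ are rational homology spheres with a uniform spectral gap on both functions and coexact 1-forms.
\end{thm}

The fundamental group of a hyperbolic 3-manifold never has property (T). We show that it can nevertheless inherit the first cohomology of a prescribed quotient.

\begin{thm}\label{thm:group}
For every finitely presented group $G$ there are a closed orientable arithmetic hyperbolic 3-manifold $M$, tiled by regular right-angled dodecahedra, and a surjection $\varphi\colon\pi_1(M)\to G$ such that
\[
\varphi^*\colon H^1(G;\rho)\longrightarrow H^1(M;\rho\circ\varphi)
\]
is an isomorphism for every unitary representation $\rho$ of $G$. If $G$ has property (T), then $\lambda$ is bounded away from zero on the covers of $M$ defined by the finite index subgroups of $G$.
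\end{thm}

The examples in the main theorem of \cite{AAGLZ} are integer homology spheres. This feature cannot be kept: the two gaps force the largest possible order of torsion growth.

\begin{thm}\label{thm:torsion}
For every $\lambda>0$ there are $c,C>0$ such that all but finitely many closed orientable hyperbolic 3-manifolds $M$ with $\lambda(M)\geq\lambda$ satisfy
\[
c\vol(M)\leq\log|H_1(M;\Z)|\leq C\vol(M).
\]
\end{thm}

\subsection{Relation to other work}
Zung \cite{Zung} constructed rational homology spheres with metrics of bounded geometry and a uniform gap in all degrees, and left the hyperbolic case open. He also proved that such sequences have superpolynomial torsion growth. Theorem~\ref{thm:torsion} improves this to the sharp exponential rate for hyperbolic manifolds. Exponential growth was proved in \cite{AAGLZ} under the different hypothesis of bounded rank and a coexact gap. Lin--Lipnowski \cite{LL26} recently answered \cite[Question 2]{AAGLZ} using quotients of cyclic covers of a mapping torus. The gap on functions tends to zero in their families.

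Several of our tools have precedents. Proposition~\ref{prop:surgery} is an equivariant counterpart of Zung's passage from 2-complexes to 3-manifolds by Dehn surgery. Coloured polyhedra are classical \cite{DJ}, and Ferrari--Kolpakov--Reid \cite{FKR} used coloured dodecahedra to build arithmetic rational homology spheres. Free orientation-reversing involutions of surfaces also appear in \cite{LL26}. For Theorem~\ref{thm:torsion}, the step from real to integral fillings is in the spirit of Bader--Sauer \cite{BS26}. The step from linear fillings to Gromov hyperbolicity goes back to Gersten, and is applied to expanders in \cite{KN,Rudd}. The final contradiction is the usual index-theoretic approach to the zero-in-the-spectrum question \cite{Lott}.

\subsection{Organization}
Section~\ref{sec:heur} sketches the ideas. Section~\ref{sec:prelim} contains preliminaries, including a version of Theorem~\ref{thm:group} with no geometric conclusion. Section~\ref{sec:con} constructs the arithmetic manifolds. We prove Theorems~\ref{thm:tower} and \ref{thm:group} in Section~\ref{sec:pf12}, and Theorem~\ref{thm:torsion} in Section~\ref{sec:pf3}. Section~\ref{sec:q} lists what remains open.

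\section{Heuristics}\label{sec:heur}

Draw the relators of $G$ as a link in a connected sum of copies of $S^1\times S^2$, and do surgery with a large positive framing. The linking matrix, with entries in $\Z G$, is then positive definite in every unitary representation. This kills all first cohomology that does not come from $G$.

Long Dehn surgeries produce short geodesics, so they are unsuited to arithmetic examples. We use a second source of positivity. Let $X$ be a manifold with geodesic boundary and an orientation-reversing involution $\tau$. By Stokes' theorem, $\int_{\partial X}u\cup\tau^*u=0$ for every $u\in H^1(X)$. Suppose we close $X$ with pieces, called plugs, on whose cohomology this quadratic form is positive definite. Then every class on the closed manifold vanishes on the plugs. Using the universality of the Borromean rings, we find manifolds $X$ of sufficient generality with only three kinds of boundary component. It remains to build three plugs from dodecahedra.

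For Theorem~\ref{thm:torsion}, the gap makes linking numbers nearly local. If every ball of a fixed radius contains two cycles with non-integral linking number, then distant balls contribute independently to $H_1$. Otherwise a geometric limit is acyclic and Gromov hyperbolic, and such a manifold has zero in its spectrum.

\section{Preliminaries on twisted cohomology}\label{sec:prelim}

We regard a unitary representation $\rho$ as an orthogonal representation on a real Hilbert space $\cH$. Cohomology is unreduced, and has real coefficients unless others are indicated. The inner product defines a real-valued cup product. For a compact oriented 3-manifold $X$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int_{\partial X}u\cup v=0\qquad\text{for all }u,v\in H^1(X;\rho).
\end{equation}
A surjection of groups induces an injection on $H^1$. If a 1-cocycle vanishes on a set of elements that act trivially on $\cH$, then it descends to the quotient by their normal closure, since they lie in the kernel of the associated affine action.

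\begin{prop}\label{prop:surgery}
For every finitely presented group $G$ there are a closed oriented 3-manifold $N$ and a surjection $\pi_1(N)\to G$ that induces an isomorphism on $H^1(\,\cdot\,;\rho)$ for every unitary representation $\rho$ of $G$.
\end{prop}

\begin{proof}
Write $G=F/\langle\!\langle r_1,\dots,r_l\rangle\!\rangle$, where the free group $F$ is the fundamental group of a connected sum of copies of $S^1\times S^2$. Let $Z$ be the exterior of a link representing the $r_j$. Let $p\colon\pi_1(Z)\to F$ be the natural surjection and $s$ a homomorphic section. Choose meridians and longitudes $m_j,\ell_j\in\pi_1(Z)$ with $p(\ell_j)=r_j$, forming positively oriented bases on $\partial Z$. Each $s(r_j)^{-1}\ell_j$ is a product of conjugates of the $m_i^{\pm1}$. Let $C$ be the total number of factors.

Let $u\colon\pi_1(Z)\to\cH$ be a cocycle for $\rho$, and let $u'$ be the cocycle $u\circ s\circ p$. The $m_j$ and $\ell_j$ act trivially on $\cH$. Hence $u'(m_j)=0$, and $u(\ell_j)-u'(\ell_j)$ is a sum of terms $\pm\rho(g)u(m_i)$, one for each factor. By \eqref{eq:stokes}, $\sum_j\inner{u(m_j)}{u'(\ell_j)}=0$. Therefore
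\begin{equation}\label{eq:framing}
\Big|\sum_j\inner{u(m_j)}{u(\ell_j)}\Big|\leq C\sum_j\norm{u(m_j)}^2 .
\end{equation}
Fix $n>C$ and let $N$ be the filling of $Z$ along the slopes $\ell_jm_j^n$. If $u$ comes from $\pi_1(N)$, then $u(\ell_j)=-n\,u(m_j)$, and \eqref{eq:framing} forces $u(m_j)=u(\ell_j)=0$. These elements normally generate the kernel of $\pi_1(N)\to G$, so $u$ descends to $G$.
\end{proof}

The next lemma is a standard ultraproduct argument; compare \cite{BS23}.

\begin{lem}\label{lem:gap}
Let $M$ be a closed orientable hyperbolic 3-manifold and $\varphi\colon\pi_1(M)\to G$ a surjection. Suppose that $H^1(M;\rho\circ\varphi)=0$ for every unitary representation $\rho$ of $G$. Then $\lambda$ is bounded away from zero on the covers of $M$ defined by the finite index subgroups of $G$.
\end{lem}

\begin{proof}
Otherwise there are finite index subgroups $G_n$ and unit eigenforms $\alpha_n$ on the corresponding covers, with eigenvalues tending to zero. View $\alpha_n$ as an equivariant 1-form on $\mathbb H^3$ with values in $\ell^2(G/G_n)$. It has norm one on a fundamental domain for $\pi_1(M)$. Interior elliptic estimates, applied to each coordinate and summed, bound each derivative of $\alpha_n$ on compact sets uniformly in $n$. So the pointwise ultralimit $\alpha$ is a smooth equivariant form with values in the ultraproduct of the spaces $\ell^2(G/G_n)$. It has norm one and satisfies $d\alpha=0$ and $d^*\alpha=0$. By hypothesis $\alpha=df$ for an equivariant $f$. Then $\norm\alpha^2=\inner{f}{d^*\alpha}=0$, a contradiction.
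\end{proof}

\section{Construction}\label{sec:con}

Pentagons and dodecahedra are always regular, right-angled and hyperbolic. Tilings are face-to-face.

\subsection{Coloured polyhedra and plugs}
Let $A\cong(\Z/2)^3$ be generated by $e_1,\dots,e_4$ with $e_1+e_2+e_3+e_4=0$. Let $P$ be a right-angled polyhedron tiled by dodecahedra. Designate some pairwise disjoint faces as \emph{windows}. Colour the other faces with $1,2,3,4$ so that adjacent faces have different colours. Put
\[
X(P)=(P\times A)/\!\sim,\qquad (x,g)\sim(x,g+e_i)\text{ if $x$ lies in a face of colour $i$}.
\]
Any three of the $e_i$ are independent, so $X(P)$ is a hyperbolic manifold with geodesic boundary. It is oriented by the parity of $g$.

The sides of a window $F$ inherit colours, and the same recipe defines a closed surface $\Sigma(F)$. Our windows always have at least three colours, so each $\Sigma(F)$ is connected. These surfaces are the components of $\partial X(P)$.

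A nontrivial character of $A$ is determined by the set $I$ of colours on which it equals $-1$. This set is a pair or the set of all four colours. Let $P_I$ be the union of the faces with colours in $I$. The $I$-isotypic cellular cochains on $X(P)$ are the cochains on $P$ that vanish on $P_I$. Since $P$ is contractible, the isotypic parts of $H^1$ are
\begin{equation}\label{eq:iso}
H^1(X(P))_I=\{\text{locally constant functions on }P_I\}/\{\text{constants}\},
\end{equation}
and the trivial character contributes nothing. The same description holds for $\Sigma(F)$, compatibly with restriction.

Let $\tau$ be the action of $e_1$. It reverses orientation. Define a quadratic form on $H^1(\Sigma(F))$ by
\[
Q(u)=\int_{\Sigma(F)}u\cup\tau^*u .
\]

A \emph{plug} for the coloured polygon $F$ is a compact connected orientable hyperbolic 3-manifold $V$, tiled by dodecahedra, with geodesic boundary identified with $\Sigma(F)$ as a tiled surface, such that $H^1(V)$ injects into $H^1(\Sigma(F))$ and $Q$ is semidefinite on its image. We also allow $V=\Sigma(F)/\sigma$, under the same cohomological conditions, where $\sigma$ is a free orientation-reversing involution preserving the tiling. Attaching such a plug means gluing $\Sigma(F)$ to itself by $\sigma$. Topologically, this attaches a twisted $I$-bundle.

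A plug is \emph{definite} if $Q$ is definite on $H^1(V)$. It \emph{links} a pair $I$ if every $u\in H^1(V)$ with $Q(u)=0$ has zero $I$-component on $\Sigma(F)$. A definite plug links every pair.

Permuting the colours $2,3,4$ carries plugs to plugs. Since $Q(\tau^*u)=-Q(u)$, changing the attaching map by $\tau$ reverses the sign of a plug and preserves the pairs it links. \emph{We always attach plugs so that $Q\geq0$}, using the boundary orientation of the manifold being filled.

Suppose $P$ has windows $F_0,\dots,F_r$, and $F_1,\dots,F_r$ have plugs. For a pair $I$, let $\cG_I$ be the graph whose vertices are the faces with colours in $I$. Two faces are joined if they are adjacent, or if both border a window $F_j$, $j\geq1$, whose plug links $I$.

\begin{lem}[Gluing lemma]\label{lem:glue}\leavevmode
\begin{enumerate}
\item[(a)] If all six graphs $\cG_I$ are connected, then $F_0$ has a definite plug.
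\item[(b)] If $r=0$ and every component of every $\cG_I$ contains a face bordering $F_0$, then $X(P)$ is a plug for $F_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be $X(P)$ with the given plugs attached, and let $u\in H^1(V)$. Write $Q_j$ for the value of $Q$ on $u|_{\Sigma(F_j)}$. By \eqref{eq:stokes}, $Q_0=-\sum_{j\geq1}Q_j\leq0$. The union of all coloured faces is connected, so only pairs contribute to \eqref{eq:iso}.

For (a), suppose $Q_0=0$. Then every $Q_j$ vanishes. So the function representing the $I$-component of $u|_{X(P)}$ is constant along the edges of $\cG_I$. Hence $u|_{X(P)}=0$. By injectivity, $u$ vanishes on each plug too. The gluing surfaces are connected, so $u=0$ by Mayer--Vietoris.

For (b), we have $Q_0=0$, and restriction to $\Sigma(F_0)$ is injective by \eqref{eq:iso}.
\end{proof}

\subsection{Folding a hexagon}
Two pentagons glued along a side form a right-angled hexagon with two opposite long sides. Call the two vertices not on the long sides the \emph{apexes}.

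\begin{lem}\label{lem:fold}
Colour this hexagon $(1,x,y,z,x,y)$ in cyclic order, where $\{x,y,z\}=\{2,3,4\}$ and the long sides have colours $1$ and $z$. Then it has a plug that links every pair other than $\{1,z\}$.
\end{lem}

\begin{proof}
We may take the colouring $(1,2,3,4,2,3)$. The associated surface $\Sigma$ has Euler characteristic $8(1-\frac62+\frac64)=-4$. Let $r$ be the reflection of the hexagon fixing the apexes. Let $\theta$ be the automorphism of $A$ exchanging $e_1$ with $e_4$ and $e_2$ with $e_3$. Put $\iota=e_2+e_3=e_1+e_4$. Then $\theta g=g$ for even $g$, and $\theta g=g+\iota$ for odd $g$. Define isometries of $\Sigma$ by
\[
J(x,g)=(rx,\theta g+e_2),\qquad \sigma(x,g)=\tau J(x,g)=(rx,\theta g+e_1+e_2).
\]
The map $J$ preserves orientation and $J^2=\iota$, while $\sigma$ is an orientation-reversing involution. A point on the axis of $r$ has stabilizer in $\langle e_2,e_3\rangle$. This group contains $\theta g+g$ but not $e_1+e_2$, so $\sigma$ is free. The cohomology of $\Sigma/\sigma$ is the $\sigma$-invariant part of $H^1(\Sigma)$.

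The involution $\iota$ commutes with $\sigma$ and $\tau$. Its eigenspaces $H_+,H_-\subset H^1(\Sigma)$ are therefore $\sigma$-invariant and $Q$-orthogonal. We treat them separately.

The fixed points of $\iota$ are the four points over the apexes. At each of them, $J$ is a quarter turn that moves an even copy of the hexagon across its side of colour $2$. Colour $2$ precedes colour $3$ at both apexes, so the four turns have the same sense. Choose the orientation so that $J$ is $w\mapsto iw$ in a local coordinate at each. A holomorphic 1-form $\omega$ with $J^*\omega=-i\omega$ vanishes to order at least two at these four points. A nonzero holomorphic 1-form on $\Sigma$ has only four zeros, so $\omega=0$. Thus $J^*=i$ on all $\iota$-anti-invariant holomorphic forms, and $J^*$ is the Hodge star on $H_-$, up to an overall sign. If $u\in H_-$ is $\sigma$-invariant, then $\tau^*u=(J^{-1})^*u$. So $Q$ is definite on such classes.

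By \eqref{eq:iso}, $H_+$ is the sum of the lines belonging to the pairs $\{2,3\}$ and $\{1,4\}$. Both are preserved by $\sigma$. The reflection $r$ preserves each of the two arcs coloured by $\{2,3\}$, and the corresponding character is $-1$ on $e_1+e_2$. So $\sigma$ acts on the first line by $-1$. On the second line $\tau$ is a scalar, so $Q=0$ there. Hence $Q$ is semidefinite on $H^1(\Sigma/\sigma)$, and its null vectors lie in the $\{1,4\}$-line.
\end{proof}

\subsection{Plugs for pentagons}
Label the faces of a dodecahedron $D$ by $n,u_i,h_i,s$, with $i\in\Z/5$. The $u_i$ form a ring around $n$, the $h_i$ form a ring around $s$, and $u_i$ borders $h_i$ and $h_{i+1}$.

Let $D_2$ be the double of $D$ along $s$. Its faces are $n,u_i,h_i,v_i,n'$, where $v_i$ and $n'$ are the mirror images of $u_i$ and $n$. In $D_2$ each $h_i$ is a hexagon whose long sides border $h_{i\pm1}$.

\begin{lem}\label{lem:cap}
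Every pentagon on which all four colours appear has a plug.
\end{lem}

\begin{proof}
Such a colouring is unique up to symmetry and permutation of the colours, and the hypothesis of Lemma~\ref{lem:glue}(b) is invariant under all permutations. Take $P=D_2$ with the single window $u_4$, and colour
\begin{gather*}
n=n'=1,\qquad (u_0,\dots,u_3)=(3,4,3,2),\\
(h_0,\dots,h_4)=(4,1,2,4,1),\qquad (v_0,\dots,v_4)=(2,4,3,2,3).
\end{gather*}
The window borders $n,u_0,h_0,h_4,u_3$, which show all four colours. The paths below cover the vertices of each $\cG_I$, and each path contains one of these five faces.
\begin{center}
\begin{tabular}{cl@{\qquad}cl}
\toprule
$I$&paths&$I$&paths\\
\midrule
$12$&$n\,u_3h_4v_3n'v_0h_1h_2$&$34$&$v_4h_0u_0u_1u_2h_3v_2v_1$\\
$13$&$h_1u_0n\,u_2$;\quad $h_4v_4n'v_2$&$24$&$u_3h_3v_3$;\quad $h_0v_0v_1h_2u_1$\\
$14$&$n\,u_1h_1v_1n'$;\quad $h_0h_4h_3$&$23$&$u_0$;\quad $u_3u_2h_2v_2v_3v_4v_0$\\
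\bottomrule
\end{tabular}
\end{center}
So Lemma~\ref{lem:glue}(b) applies.
\end{proof}

With $\{x,y,z\}=\{2,3,4\}$, and up to rotation and reflection, we name three types of coloured pentagon:
\[
\text{I}:\ (x,y,x,1,z),\qquad \text{II}:\ (x,1,x,y,z),\qquad \text{III}:\ (x,1,x,1,y).
\]

\begin{lem}\label{lem:pent}
Pentagons of types I, II and III have definite plugs.
\end{lem}

\begin{proof}
\emph{Type I.} Take $P=D_2$ with windows $F_0=n$, $n'$, $h_0$, $h_2$, and colour
\[
(u_0,\dots,u_4)=(2,3,2,1,4),\quad (h_1,h_3,h_4)=(1,4,3),\quad (v_0,\dots,v_4)=(4,2,3,1,2).
\]
Then $n$ has type I, and $n'$ has a plug by Lemma~\ref{lem:cap}. The hexagon $h_0$ borders $h_1,u_0,u_4,h_4,v_4,v_0$, with colours $(1,2,4,3,2,4)$. The hexagon $h_2$ borders $h_1,u_1,u_2,h_3,v_2,v_1$, with colours $(1,3,2,4,3,2)$. By Lemma~\ref{lem:fold}, they have plugs linking all pairs other than $\{1,3\}$ and $\{1,4\}$ respectively.

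The only coloured faces bordering neither hexagon are $u_3$ and $v_3$. Each has colour $1$ and has neighbours of colours $2,3,4$. For $I=\{1,2\},\{2,3\},\{2,4\},\{3,4\}$, both hexagons link $I$, and their neighbours are joined by $h_1$, $u_0u_1$, $v_0v_1$, $h_3h_4$ respectively. For $I=\{1,3\}$, the window $h_2$ joins $h_1,u_1,v_2$, and the path $v_2v_3h_4u_3$ reaches the remaining vertices. For $I=\{1,4\}$, the window $h_0$ joins $h_1,u_4,v_0$, and the path $u_4u_3h_3v_3$ reaches the rest. So Lemma~\ref{lem:glue}(a) applies.

\emph{Types II and III.} Take $P=D$ with windows $F_0=n$, $h_0$, $h_2$. Here $h_0$ borders $u_4,u_0,h_1,s,h_4$, and $h_2$ borders $h_1,u_1,u_2,h_3,s$. Use the following colourings in turn.
\begin{center}
\begin{tabular}{ccccc}
\toprule
$(u_0,\dots,u_4)$&$(h_1,h_3,h_4,s)$&type of $h_0$&type of $h_2$&type of $n$\\
\midrule
$(4,3,2,1,2)$&$(2,4,3,1)$&I&I&II\\
$(1,3,1,2,3)$&$(4,3,4,2)$&I&II&III\\
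\bottomrule
\end{tabular}
\end{center}
In each row $h_0$ and $h_2$ already have definite plugs. The only coloured face bordering neither of them is $u_3$, and it has neighbours of the three other colours. The faces $h_1,s,u_0,u_1$ have distinct colours. So a pair $I$ either contains the colour of $h_1$ or $s$, which border both windows, or consists of the colours of the adjacent faces $u_0,u_1$. Thus every $\cG_I$ is connected.
\end{proof}

\subsection{Plugs for strips}
Let $S_k$ be a strip of $k$ pentagons, in which the $j$th pentagon has vertices $p_{j-1},p_j,q_j,r_j,q_{j-1}$ in cyclic order. It is a right-angled polygon. Its sides are the bottom $B$ from $p_0$ to $p_k$, the ends $E_0=p_0q_0$ and $E_k=p_kq_k$, and the top sides $T_0,\dots,T_k$, where $q_j\in T_j$. Colour
\[
B=1,\qquad E_0=E_k=3,\qquad T_j=2\text{ for even $j$},\qquad T_j=1\text{ for odd $j$}.
\]

\begin{prop}\label{prop:strips}
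The strips $S_1$, $S_2$ and $S_4$ have definite plugs.
\end{prop}

\begin{proof}
The pentagon $S_1$ has type III. For $k=2,4$, let $P$ be the union of $k$ dodecahedra, one standing on each pentagon of $S_k$. Besides the base $F_0=S_k$, it has a face for each side of the strip and a face above each vertex $p_j,q_j,r_j$. We name these faces after the corresponding sides and vertices. It also has a top face $z_j$ over the $j$th pentagon. Among the faces off the base, two vertex faces are adjacent when their vertices span an edge of the tiling. A vertex face borders the sides containing its vertex, and the top faces of the pentagons containing it.

Declare the pentagonal faces $p_0,r_1,\dots,r_k,p_k$ to be windows as well. Keep the colours of the sides, and set
\[
z_j=4,\qquad q_0=q_k=1,\qquad (p_j,q_j)=\begin{cases}(3,2)&j\text{ odd},\\(2,3)&j=2,\ k=4.\end{cases}
\]
The colouring is symmetric under reversal of the strip. The window $p_0$ borders $E_0,B,p_1,z_1,q_0$, with colours $(3,1,3,4,1)$. The window $r_j$ borders $T_{j-1},T_j,q_j,z_j,q_{j-1}$. This gives $(2,1,2,4,1)$ for $r_1$, and $(1,2,3,4,2)$ for $r_2$ when $k=4$. So all these windows have type II or III, and have definite plugs.

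Every coloured face borders one of these windows, except $p_2$ when $k=4$. That face has neighbours $B,q_2,z_2$ of the three other colours. It therefore suffices to connect the neighbours of the different windows in each $\cG_I$.
\begin{itemize}
\item The windows $p_0,r_1$ share $q_0,z_1$, of colours $1,4$. For $I=\{2,3\}$, use the edge $E_0T_0$.
\item The windows $r_1,r_2$ share $T_1,q_1$, of colours $1,2$. For $I=\{3,4\}$, use the path $z_1p_1z_2$.
\end{itemize}
By symmetry this settles $k=2$, and each half of the strip for $k=4$. In the latter case $r_2,r_3$ share $T_2,q_2$, of colours $2,3$. For $I=\{1,4\}$, use the face $B$, which borders both $p_0$ and $p_4$. Now apply Lemma~\ref{lem:glue}(a).
\end{proof}

\subsection{Assembling the pieces}\label{sec:assemble}
We use the following theorem of Hilden--Lozano--Montesinos--Whitten \cite{HLMW}: \emph{every closed oriented 3-manifold $N$ is a finite cover of $S^3$ branched over the Borromean rings, with all branching indices in $\{1,2,4\}$.} Fix such a cover.

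Take indices modulo $3$. Realize the rings in $\R^3\cup\{\infty\}$ as the ellipses
\[
x_i=0,\qquad x_{i+1}^2/4+x_{i+2}^2=1 .
\]
Each octant has six faces. In the plane $x_i=0$, these are a face $a_i$ inside the ellipse and a face $b_i$ outside it. The faces $a_i$ and $b_i$ meet along the ellipse. Along the $x_{i+2}$-axis we see, in order, the edges $a_i\cap a_{i+1}$, $b_i\cap a_{i+1}$ and $b_i\cap b_{i+1}$.

Lift this cell decomposition to $N$, and let $\Omega$ be its set of 3-cells. Crossing a face defines involutions $a_i,b_i$ of $\Omega$, each of which changes the sign of $x_i$ only. The $a_i$ generate a free action of $(\Z/2)^3$, as do the $b_i$, and $b_i$ commutes with $a_{i+1}$. Each orbit of $\langle a_i,b_i\rangle$ is a cycle of length $2k$, where $k\in\{1,2,4\}$ is a branching index.

Let $K$ be the dual 2-skeleton, so that $\pi_1(K)=\pi_1(N)$. It has vertex set $\Omega$ and edges labelled $a_i,b_i$. Its 2-cells are the $a_ia_j$-, $b_ib_j$- and $b_ia_{i+1}$-squares and the $a_ib_i$-cycles.

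Now relabel the faces of a dodecahedron. Let $a_1,a_2,a_3$ surround one vertex and $b_1,b_2,b_3$ the opposite vertex. Call the other six faces $t_i,w_i$, in such a way that
\[
w_i\text{ borders }a_i,\ a_{i+1},\ t_{i+1},\ b_i,\ t_i\quad\text{in cyclic order}.
\]
Then $t_i$ borders $a_i,w_i,b_i,b_{i-1},w_{i-1}$. Take one dodecahedron for each $(\omega,\epsilon)\in\Omega\times\Z/2$. Using identity maps, glue it to $(a_i\omega,\epsilon)$ along $a_i$, to $(b_i\omega,\epsilon)$ along $b_i$, and to $(\omega,\epsilon+1)$ along each $t_i$. Call the result $X$.

Four dodecahedra surround each interior edge and eight surround each interior vertex. So $X$ is a connected hyperbolic manifold whose geodesic boundary is made of the faces $w_i$. It is oriented by the parity of $\epsilon$ plus the number of negative coordinates of $\omega$. The map $\tau\colon\epsilon\mapsto\epsilon+1$ reverses orientation and preserves each boundary component.

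\begin{lem}\label{lem:block}
Each component of $\partial X$, with the involution $\tau$, is isomorphic to $(\Sigma(S_k),\tau)$ for some $k\in\{1,2,4\}$. The quotient of $\pi_1(X)$ by the normal closure of the boundary subgroups is $\pi_1(N)$. The quotient map factors through $\pi_1(X/\tau)$, and it kills the fundamental group of each component of $\partial X/\tau$.
\end{lem}

\begin{proof}
The pentagons $w_i$ of one boundary component are indexed by $\mathcal C\times\Z/2\times\Z/2$. Here $\mathcal C$ is an $a_ib_i$-cycle of length $2k$, and the other factors are flipped by $a_{i+1}$ and $\tau$. Let $e_1$ act by $\tau$, let $e_2$ act by $a_{i+1}$, and let $e_3$ act by the reflection of $\mathcal C$ reversing a chosen $a_i$-edge. These commuting isometries permute the pentagons freely. The $k$ consecutive pentagons starting at the chosen edge form a strip that is a fundamental domain. Its $t_i$-sides form $B$ and are fixed by $e_1$. Its ends are fixed by $e_3$. Its top sides are alternately $a_{i+1}$-sides and $t_{i+1}$-sides, fixed by $e_2$ and $e_1$. This is the colouring of $S_k$.

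The group $\pi_1(X)$ is computed by the dual 2-complex. This has vertex set $\Omega\times\Z/2$, edges labelled $a_i,b_i,t_i$, and squares of the forms $a_ia_j$, $b_ib_j$, $t_ia_i$, $t_ib_i$, $t_ib_{i-1}$. By the description above, killing the loops in $\partial X$ amounts to identifying the three $t$-edges at each vertex and filling the $b_ia_{i+1}$-squares and the $a_ib_i$-cycles. The result has the fundamental group of $K\times[0,1]$. The map to $\pi_1(K)$ forgets $\epsilon$, so it factors through $\pi_1(X/\tau)$. The loops in a component of $\partial X/\tau$ are generated by $b_ia_{i+1}$-squares and $a_ib_i$-cycles, which bound in $K$.
\end{proof}

Attach a definite plug $V_j$ to each component $\Sigma_j$ of $\partial X$, using Proposition~\ref{prop:strips}. The result is a closed orientable hyperbolic 3-manifold $M$ tiled by dodecahedra. Its fundamental group has finite index in the symmetry group $[4,3,5]$ of the right-angled dodecahedral tiling of $\mathbb H^3$. That Coxeter group is arithmetic \cite[Chapter 13]{MR}, so $M$ is arithmetic.

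\section{Proofs of Theorems \ref{thm:tower} and \ref{thm:group}}\label{sec:pf12}

\begin{proof}[Proof of Theorem \ref{thm:group}]
Let $N$ be given by Proposition~\ref{prop:surgery}, and build $M$ from $N$ as in Section~\ref{sec:assemble}. Each $\pi_1(\Sigma_j)$ dies in $\pi_1(N)$. By van Kampen's theorem and Lemma~\ref{lem:block}, there is therefore a surjection $\pi_1(M)\to\pi_1(N)$ whose kernel is normally generated by the groups $\pi_1(V_j)$.

Let $\rho$ be a unitary representation of $\pi_1(N)$ on $\cH$, and let $u\in H^1(M;\rho)$. On $X$, the local system is pulled back from $X/\tau$, so $\tau^*(u|_X)\in H^1(X;\rho)$ is defined. The local system is trivial on $V_j$ and on $\Sigma_j/\tau$. Hence
\[
u|_{V_j}=\sum_\alpha u_{j,\alpha}\otimes\xi_\alpha ,
\]
with $u_{j,\alpha}\in H^1(V_j)$ and $\xi_\alpha\in\cH$ orthonormal, and $\tau$ acts only on the first factor over $\Sigma_j$. By \eqref{eq:stokes},
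\[
0=\int_{\partial X}u\cup\tau^*u=\sum_{j,\alpha}Q(u_{j,\alpha}).
\]
The plugs are positive definite, so every $u_{j,\alpha}$ is zero. A cocycle representing $u$ thus vanishes on each $\pi_1(V_j)$, since these groups act trivially. It therefore descends to $\pi_1(N)$. So $H^1(N;\rho)\to H^1(M;\rho)$ is an isomorphism. Composing with $\pi_1(N)\to G$ proves the first assertion.

If $G$ has property (T), then $H^1(G;\rho)=0$ for every unitary $\rho$ by Delorme's theorem \cite[Theorem 2.12.4]{BHV}. The second assertion now follows from Lemma~\ref{lem:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
The group $\SL_3(\Z)$ is finitely presented and has property (T) \cite{BHV}. Apply Theorem~\ref{thm:group} to it, and let $M_i$ be the cover defined by the kernel of reduction modulo $2^i$.
\end{proof}

\section{Proof of Theorem \ref{thm:torsion}}\label{sec:pf3}

Let $\cM$ be the set of closed oriented hyperbolic 3-manifolds with $\lambda(M)\geq\lambda$. All constants in this section, including those implied by $\lesssim$, may depend on $\lambda$.

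\subsection{Linking numbers}
A coexact spectral gap bounds the injectivity radius from below; see \cite[Section 2.6]{AAGLZ} and \cite[Proposition 5.1]{LL22}. So the members of $\cM$ have triangulations of bounded degree whose simplices are uniformly bilipschitz to standard ones \cite{BDG}. In particular, only finitely many members have volume below a given bound.

Give simplicial chains the $\ell^2$ norm, and identify them with cochains. The $L^2$ filling constants of such a triangulation are comparable to those of the manifold; see \cite{Dod} and \cite[Section 3]{Zung}. Hence the simplicial Laplacians $\Delta_1$ and $\Delta_2$ have spectrum in a fixed interval $[\kappa,\kappa^{-1}]$ with $\kappa>0$.

Put $L=\partial^*\Delta_1^{-1}$, so that $\partial La=a$ for every 1-cycle $a$. For an integral 1-cycle $a$ and an integral 2-cocycle $b$, define
\[
\lk(a,b)=\inner{La}{b}.
\]
If $a=\partial y$ with $y$ integral, then $La-y$ is a real 2-cycle, hence a boundary. So in that case $\lk(a,b)=\inner yb\in\Z$.

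Approximating $1/t$ uniformly on $[\kappa,\kappa^{-1}]$ gives, for each $\eta>0$, a polynomial $p$ independent of $M$ such that
\begin{equation}\label{eq:local}
\norm{L-L'}\leq\eta,\qquad L'=\partial^*p(\Delta_1).
\end{equation}
The operator $L'$ enlarges supports by a distance bounded in terms of $\eta$.

\begin{prop}\label{prop:local}
There is $R\geq1$ with the following property. Let $M\in\cM$ have volume at least $R$, and let $v$ be a vertex. Then there are an integral 1-cycle $a$ and an integral 2-cocycle $b$, supported within distance $R$ of $v$ and of norm at most $R$, such that $\lk(a,b)$ has distance at least $1/R$ from $\Z$.
\end{prop}

\subsection{Geometric limits}
Suppose Proposition~\ref{prop:local} fails, and choose a counterexample $(M_n,v_n)$ for each $R=n$. A subsequence converges geometrically, together with the triangulations, to a complete oriented hyperbolic 3-manifold $Y$ of bounded geometry and infinite volume. Inequalities for compactly supported chains and forms pass to the limit. So $Y$ has the following properties.
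\begin{enumerate}
\item[(i)] The simplicial Laplacians $\Delta_1,\Delta_2$ on $\ell^2$ chains have spectrum in $[\kappa,\kappa^{-1}]$.
\item[(ii)] The Hodge Laplacian on $L^2$ forms is invertible in every degree.
\item[(iii)] $\lk(a,b)\in\Z$ for every finitely supported integral 1-cycle $a$ and 2-cocycle $b$.
\end{enumerate}
For (ii), the bound in degree one gives $\norm{\Delta f}^2\geq\lambda\norm{df}^2$ for compactly supported functions $f$. So the spectrum on functions avoids $(0,\lambda)$. Zero is not an eigenvalue because the volume is infinite. The Hodge star handles degrees two and three. Property (iii) holds because \eqref{eq:local} makes $\lk(a,b)$ the limit of the linking numbers in the $M_n$.

We show that these three properties are incompatible.

\begin{lem}[Integral fillings]\label{lem:fill}
Every finite integral 1-cycle $a$ in $Y$ bounds a finite integral chain of $\ell^1$ norm $\lesssim\norm a_1$. Every finite integral 2-cycle $z$ bounds a finite integral chain of $\ell^1$ norm $\lesssim\norm z^2$.
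\end{lem}

\begin{proof}
Orient the tetrahedra coherently. Then 3-chains are functions on the vertices of the dual graph, and $\partial$ is their gradient. By (i), every $\ell^2$ 2-cycle $z$ equals $\partial h$ for some $h\in\ell^2$ with $\norm h\lesssim\norm z$. If $z$ is integral, then $h$ is constant modulo $\Z$ and tends to zero at infinity, so $h$ is integral. An integral $\ell^2$ chain is finite and satisfies $\norm h_1\leq\norm h^2$. This proves the second claim.

For the first, put $x=La$. Closed paths in the dual graph are integral 2-cocycles, so $x$ has integral periods by (iii). Hence there is an $\R/\Z$-valued function $\theta$ on tetrahedra with $\partial\theta\equiv x$ modulo $\Z$. The function $f=e^{2\pi i\theta}$ satisfies $\norm{\partial f}\leq2\pi\norm x$. By the previous paragraph, $\partial f=\partial h$ with $\norm h\lesssim\norm x$. So $f-h$ is a constant. It has modulus one because $h$ tends to zero, and after translating $\theta$ we may assume it is $1$.

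Lift $\theta$ to $\tilde\theta$ with values in $(-\frac12,\frac12]$. Then $4|\tilde\theta|\leq|f-1|=|h|$. The chain $y=x-\partial\tilde\theta$ is integral, satisfies $\partial y=a$, and has $\norm y\lesssim\norm a$. So $\norm y_1\lesssim\norm a^2$. For a simple loop, $\norm a^2=\norm a_1$. A general integral cycle is a sum of simple loops whose $\ell^1$ norms add up to its own.
\end{proof}

\begin{lem}\label{lem:hyp}
The manifold $Y$ is Gromov hyperbolic.
\end{lem}

\begin{proof}
We work in the 1-skeleton, which is quasi-isometric to $Y$. A \emph{$t$-detour} is a path that stays at distance at least $t$ from some point $o$ of a geodesic $\gamma$ with the same endpoints. By a theorem of Bonk \cite{Bonk}, a geodesic space is hyperbolic if the least length of a $t$-detour, divided by $t$, tends to infinity. Up to bounded errors, we may assume that $t$ is an integer and that $o$ and the endpoints are vertices.

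Let $f=\max(0,t-d(o,\cdot))$, and let $g$ be the distance from the initial point of $\gamma$. Define a 1-cochain by
\[
\omega(v,v')=\tfrac12\big(f(v)+f(v')\big)\big(g(v')-g(v)\big).
\]
Both $f$ and $g$ are 1-Lipschitz, so the coboundary of $\omega$ is bounded by $1$. The cochain $\omega$ vanishes on the detour, and its sum along $\gamma$ is $t^2$. Fill the loop formed by $\gamma$ and the detour using Lemma~\ref{lem:fill}. This shows that the detour has length $\gtrsim t^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
For $d\geq1$, let $P_d\supset Y$ be the Rips complex of scale $d$ on the vertices of $Y$. There is an integral chain map $C_*(P_d)\to C_*(Y)$ that is the identity on $C_*(Y)$ and sends each simplex to a chain of bounded norm supported at bounded distance from it. To construct it, send edges to shortest paths. Fill in degrees two and three by Lemma~\ref{lem:fill}, discarding the components of each filling that miss its boundary. In higher degrees use zero, which is possible because $Y$ has no nonzero finite 3-cycles. Pulling back the cochain dual to one tetrahedron gives a compactly supported class
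\[
\beta\in H^3_c(P_d;\mathbb Q),\qquad\inner\beta{[Y]}=1 .
\]

Let $\mathcal D$ be the odd signature operator of $Y$, whose square is the Hodge Laplacian on even forms. It defines a class $[\mathcal D]$ in the locally finite K-homology group $K_1(Y)$. By (ii), $\mathcal D$ is invertible, so its coarse index in $K_1(C^*Y)$ vanishes \cite{Roe96}. For a Gromov hyperbolic space of bounded geometry, the coarse assembly map
\[
\varinjlim_d K_1(P_d)\longrightarrow K_1(C^*Y)
\]
is an isomorphism; see \cite{HR}, or combine \cite{Roe05} with \cite{Yu}. By Lemma~\ref{lem:hyp}, the image of $[\mathcal D]$ in $K_1(P_d)$ therefore vanishes for some $d$.

On the other hand, a nonzero multiple of $\beta$ is the Chern character of a compactly supported class $\xi\in K^1(P_d)$. By the index theorem in dimension three, the pairing of $\xi|_Y$ with $[\mathcal D]$ is a nonzero multiple of $\inner\beta{[Y]}$. This is a contradiction.
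\end{proof}

\subsection{Counting homology classes}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Let $R$ be as in Proposition~\ref{prop:local}, and let $M\in\cM$ have volume at least $R$. This excludes only finitely many manifolds. Take $L'$ as in \eqref{eq:local} with $\eta=1/(3R^3)$.

By bounded geometry, we can choose $m\gtrsim\vol(M)$ vertices so far apart that the pairs $(a_j,b_j)$ provided by Proposition~\ref{prop:local} lie in disjoint balls and satisfy $\inner{L'a_i}{b_j}=0$ for $i\neq j$.

Let $\emptyset\neq S\subset\{1,\dots,m\}$, and let $a=\sum_{j\in S}\pm a_j$ with any choice of signs. Since the supports are disjoint,
\[
\sum_{j\in S}\inner{(L-L')a}{b_j}^2\leq R^2\eta^2\norm a^2\leq R^4\eta^2|S| .
\]
So $|\inner{(L-L')a}{b_j}|\leq R^2\eta$ for some $j\in S$. Also $\inner{L'a}{b_j}=\pm\inner{L'a_j}{b_j}$, which is within $R^2\eta$ of $\pm\lk(a_j,b_j)$. Hence $\lk(a,b_j)$ is within $2/(3R)$ of $\pm\lk(a_j,b_j)$, and is not an integer. So $a$ is nonzero in $H_1(M;\Z)$. The $2^m$ subset sums of the $a_j$ therefore represent distinct classes, which proves the lower bound.

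For the upper bound, the finite group $H_1(M;\Z)$ is the torsion subgroup of the cokernel of $\partial\colon C_2\to C_1$. Its order divides every nonzero minor of maximal size. Each column of $\partial$ has norm $\sqrt3$, and there are $\lesssim\vol(M)$ columns. Hadamard's inequality finishes the proof.
\end{proof}

\section{Questions and remarks}\label{sec:q}

Property (T) is exactly the hypothesis needed for the vanishing in Lemma~\ref{lem:gap}. Indeed $H^1(G;\rho)$ injects into $H^1(M;\rho\circ\varphi)$, and a countable group with no unitary first cohomology has property (T) \cite[Theorem 2.12.4]{BHV}.

The gap in Theorem~\ref{thm:tower} and the constant $c$ in Theorem~\ref{thm:torsion} come from compactness arguments, and we have no numerical values for them. In particular, our results do not address the conjecture of Lin--Lipnowski \cite{LL26} that infinitely many hyperbolic rational homology spheres have coexact gap greater than $2$.

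\begin{ques}
What is the largest limit point of the numbers $\lambda(M)$?
\end{ques}

\begin{ques}
Which commensurability classes of closed hyperbolic 3-manifolds, besides the dodecahedral one, contain an infinite sequence with $\inf\lambda(M_i)>0$?
\end{ques}

\end{document}
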